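# Mean-field limits for singular Vlasov equations: Coulomb cut-off $N^{-1/2+\varepsilon}$, and no cut-off up to $|x|^{-1.858}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two mean-field limits for deterministic Newtonian particles in $\mathbb R^3$ with independent initial data. For the Coulomb or gravitational force we allow the cut-off $N^{-c}$ for every $c\in(1/3,1/2)$, where the best previous range was $c<5/12$. Without cut-off we treat forces of size $|x|^{-\alpha}$ for every $\alpha<9-\sqrt{51}=1.858\ldots$, where the best previous range was $\alpha<1.670\ldots$. In both cases all particles follow their Vlasov characteristics at a polynomial rate.

## 1. Results

Let $z_i=(x_i,v_i)\in\mathbb R^6$ solve
$$\dot x_i=v_i,\qquad \dot v_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\tag{1}$$
where the $z_i(0)$ are independent with a bounded density $f_0$. Let $\phi_{t,s}$ be the flow from time $s$ to time $t$ of
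$$\dot x=v,\qquad \dot v=E(t,x),\qquad E=K*\rho,\qquad \rho_t=\int f_t\,dv .$$
We call $f_t=f_0\circ\phi_{0,t}$ a *regular solution* of the Vlasov equation on $[0,T]$ if $\rho$ is bounded and $E$ is bounded, continuous and uniformly Lipschitz in $x$. Put $\bar z_i(t)=\phi_{t,0}(z_i(0))$.

### Previous results

For $K=\pm x/|x|^3$ cut off at distance $N^{-c}$, the limit was proved:

- for $c<1/3$ by Lazarovici and Pickl [9];
- for $c<7/18$ by Graß [6], with $\max_i|z_i-\bar z_i|\le N^{-2/9}$;
- for $c<5/12$ by Feistl-Held and Pickl [4], with error $N^{-1/6}$.

Graß identified $c=1/2$ as the barrier for comparison with mean-field trajectories.

For forces of size $|x|^{-\alpha}$ without cut-off, the limit was proved:

- for $\alpha<1$ by Hauray and Jabin [7];
- for $\alpha\le4/3$ by Graß [6];
- for $\alpha<3/2$ by Bresch, Duerinckx and Jabin [2];
- for $\alpha<\frac32+\frac{19-\sqrt{265}}{16}=1.670\ldots$ by Duerinckx and Jabin [3].

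The paper [3] treats general $L^p$ kernels and fluctuations, but gives no rate for the marginals. Nam and Nguyen [10] reach all $\alpha<2$ after adding a vanishing Brownian noise, and leave the deterministic case open.

### New results

**Theorem 1.** *Let $K=\pm x/|x|^3$ and $r=N^{-c}$ with $1/3<c<1/2$. Let $K_r$ be odd, Lipschitz and equal to $K$ on $|x|\ge r$, with*
$$|K_r|\le C(|x|+r)^{-2},\qquad|\nabla K_r|\le C(|x|+r)^{-3}.$$
*Let $f$ be a regular solution for $K$, with $\rho$ uniformly Hölder continuous in $x$. Let the particles solve (1) with $K_r$. Then for all $\varepsilon,\gamma>0$,*
$$\mathbb P\Big(\max_i\sup_{t\le T}|z_i-\bar z_i|>N^{-(1-c)/2+\varepsilon}\Big)\le C_{\varepsilon,\gamma}N^{-\gamma}.$$

The hypotheses of Graß's first main theorem imply ours for every $T$. Indeed, they give a Lipschitz flow [6, Lemma 2.1.2] and $|\nabla f_t|\le C(1+|v|)^{-3-\delta}$, so $\rho$ is Lipschitz. Since $(1-c)/2>1/4$, Theorem 1 improves both the cut-off and the error in [4, 6].

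**Theorem 2.** *Let $0<\alpha<9-\sqrt{51}$, and let $K\in C^1(\mathbb R^3\setminus\{0\})$ satisfy*
$$|K|\le C(1+|x|^{-\alpha}),\qquad|\nabla K|\le C(1+|x|^{-\alpha-1}).$$
*Let $f$ be a regular solution with $f_0\in C^2$ and, for some $q\ge0$,*
$$0<f_0\le Ce^{-|z|/C},\qquad|\nabla\log f_0|+|\nabla^2\log f_0|\le C(1+|z|)^q .$$
*There are $\beta,C>0$ such that the following holds for $1\le A\le\beta\log N$. With probability at least $1-Ce^{-A}$, the solution of (1) exists without collision on $[0,T]$, and for all $t\le T$,*
$$\max_i|z_i-\bar z_i|\le CN^{-\beta},\qquad \frac1N\sum_i|z_i-\bar z_i|^2\le \frac{CA^2}N .$$
*Moreover, however the motion is continued after a collision,*
$$\big\|\mathrm{Law}(z_1(t),\dots,z_k(t))-f_t^{\otimes k}\big\|_{TV}\le C\big(N^{-\beta}+\sqrt{k\log N/N}\big).$$

Gaussian data and both signs of the force are allowed. The mean-square bound is at the central-limit scale. For $\alpha\le4/3$, Graß's bound $N^{-1/2+\varepsilon}$ on the maximum remains sharper than ours. We do not remove the cut-off for $9-\sqrt{51}\le\alpha\le2$, so the exact Coulomb problem remains open.

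### Methods

Theorem 1 uses the second-order Gronwall argument of [9] and develops the division into good and bad particles in [4, 6]. We use arbitrarily many classes, defined locally in phase space so that they can be counted along thin tubes.

For Theorem 2 we stop the dynamics when the likelihood ratio with respect to $f_t^{\otimes N}$ becomes large. The logarithmic derivative of this ratio is the two-body statistic of [2, 8]. We average its singular part along characteristics, using the gain from transport also exploited in [3, 7, 10]. A corrector transfers this gain to the true trajectories.

Throughout, $N$ is large, $L=\log^2N$ and $\langle z\rangle=1+|z|$. Constants do not depend on $N$. Other notation in Sections 3 and 4 is local to each section.

## 2. Encounters of two trajectories

The maps $\phi_{t,s}$ preserve Lebesgue measure and are uniformly bi-Lipschitz. Let $X_t(z)$ be the position component of $\phi_{t,0}(z)$. Characteristics starting in a ball $B(a,u)\subset\mathbb R^6$ have velocities within $Cu$ of each other. Hence, for $0<u\le\infty$,
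$$\text{the image of }\mathbf 1_{B(a,u)}f_0\text{ under }X_t\text{ has density at most }C\min(1,u^3).\tag2$$

**Lemma 3.** *There is $c_0>0$ with the following property. Let $(\xi,\dot\xi)$ be the difference of two characteristics, and let $w>0$ be its norm at some time. Let $y$ be $C^1$ on an interval $J\subset[0,T]$, with $|y-\xi|+|\dot y-\dot\xi|\le c_0w$. Then for $b,r>0$ and $d\ge0$,*
$$|\{t\in J:|y|\le b\}|\le \frac{Cb}w,\qquad\int_J\frac{\mathbf 1_{|y|\ge d}}{(|y|+r)^2}\,dt\le\frac C{w(d+r)}.$$

*Proof.* We have $|\ddot\xi|\le Cw$, and we can choose $c_0$ so that $|(\xi,\dot\xi)|\ge8c_0w$ at all times. The first bound is trivial if $b\ge c_0w$.

Otherwise cut $J$ into $O(1)$ intervals on which $\dot\xi$ varies by at most $c_0w$. If $|y(t_0)|\le b$ in one of them, then $|\dot\xi(t_0)|\ge6c_0w$. The component of $\dot y$ along $\dot\xi(t_0)$ is then at least $4c_0w$ on that whole interval. This proves the first bound. The second follows by summing over dyadic values of $|y|+r$. ∎

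## 3. Proof of Theorem 1

An event is *overwhelming* if it fails with probability at most $Ce^{-L/C}$. We may intersect polynomially many such events.

### 3.1 Levels

Put $\kappa=1/(Nr)$ and $M=Nr^2$. Fix an integer $m\ge2$ so large that $\Lambda=N^{(3c-1)/(2m-1)}$ satisfies $\Lambda^4\le M$ and $\Lambda\le N^\varepsilon$. For $0\le k\le m$ set
$$a_k=r\Lambda^k,\qquad u_k=\Lambda\kappa/a_k,\qquad p_k=1/(Na_k^2).$$
Direct substitution gives, for $1\le l\le m$,
$$\begin{gathered}\kappa=r/M,\qquad a_m^2=\Lambda\kappa,\qquad \Lambda a_m=u_{m-1}\le u_0\le1,\\ u_{l-1}^3\le p_l,\qquad Na_l^2u_{l-1}^4\le p_l\le1.\end{gathered}\tag3$$

Let $w_{ij}=|z_i(0)-z_j(0)|$ and $d_{ij}=\min_{t\le T}|\bar x_i-\bar x_j|$. We give each particle a level $k(i)$, and will show that its deviation is at most of order $a_{k(i)}$.

For $l=m,m-1,\dots,1$ in turn, give level $l$ to every unassigned $i$ for which some $j\ne i$ satisfies
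$$w_{ij}\le u_{l-1},\qquad d_{ij}\le a_{\max(l,k(j))}.$$
The number $\max(l,k(j))$ is already known at stage $l$. We call $j$ a *witness* for $i$. All remaining particles get level $0$. By construction,
$$k(i)<l\le m\ \text{ and }\ w_{ij}\le u_{l-1}\quad\Longrightarrow\quad d_{ij}>a_{\max(l,k(j))}.\tag4$$

Join two particles of level $m$ if $w_{ij}\le u_{m-1}$, and call the connected components *clusters*. Every other particle is a cluster by itself. We say that $j$ is *external* to $i$ if it lies in another cluster.

We have $Nu_{m-1}^6=N^{-1/2}\Lambda^9M^{-3/2}\le N^{-1/4}$. Counting trees shows that a cluster with more than $n$ particles exists with probability at most $C_nN^{1-n/4}$. We may therefore assume that all clusters have at most $n=n(\gamma)$ particles.

**Lemma 4.** *Let $k(i)=k$ and let $j$ be external to $i$.*

*(a) If $d_{ij}\le a_{\max(k,k(j))}$, then $w_{ij}>u_{\min(k,m-1)}$.*

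*(b) We have $\displaystyle\omega_{ij}:=\frac1N\int_0^T(|\bar x_i-\bar x_j|+r)^{-2}dt\le C_1a_k/\Lambda$.*

*Proof.* (a) If $k<m$, use (4) with $l=k+1$. If $k=m>k(j)$, use (4) for $j$ with $l=m$. If both levels equal $m$, use the definition of a cluster.

(b) Lemma 3 gives $\omega_{ij}\le C/(Nw_{ij}(d_{ij}+r))$. There are three cases.

- If $d_{ij}\le a_k$, then (a) gives $\omega_{ij}\le C\kappa/u_k=Ca_k/\Lambda$.
- If $a_{l-1}<d_{ij}\le a_l$ with $l>k$, then (4) gives $\omega_{ij}\le C/(Nu_{l-1}a_{l-1})=Cr/\Lambda$.
- If $d_{ij}>a_m$, then $\omega_{ij}\le T/(Na_m^2)=Tr/\Lambda$. ∎

### 3.2 Counting

We say that a function $Y\ge0$ on $\mathbb R^6$ has *size* $\bar Y$ if
$$\int_{B(a,u)}Yf_0\le\bar Y\min(1,u^3)\qquad\text{for all }a\text{ and all }0<u\le\infty.$$

Suppose $|z-a|\le w$, $b\le w$, and $|X_t(z)-X_t(a)-h|\le b$ at some time. Then this distance stays below $2b$ on an adjacent time interval of length $b/(Cw)$. Integrating in time and using (2) gives two bounds, valid for $b\le u\le1$. First,
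$$\int\mathbf 1\big\{|z-a|\le u,\ \min_t|X_t(z)-X_t(a)|\le b\big\}f_0\,dz\le Cb^2u^4.\tag5$$
Second, for an interval $I\subset[0,T]$ and $h\in\mathbb R^3$, the function
$$\frac{\mathbf 1\big\{|z-a|>u,\ \min_{t\in I}|X_t(z)-X_t(a)-h|\le b\big\}}{|z-a|}\quad\text{has size }Cb^2\Big(|I|+\frac bu\Big).\tag6$$

**Lemma 5.** *Fix $i$ and condition on $z_i(0)$. Let $Y$ be bounded, of size $\bar Y$, and put $Y_j=Y(z_j(0))$. With overwhelming probability,*
$$\sum_{j\ne i}Y_j\le2N\int Yf_0+L\sup Y,\tag7$$
$$\sum_{j\ne i,\ k(j)=l}Y_j\le CL^2\big(\bar Y/a_l^2+\sup Y\big)\qquad(1\le l\le m).\tag8$$

*Proof.* A sum of independent variables in $[0,B]$ exceeds twice its mean plus $LB$ with probability at most $e^{-L}$. This Chernoff bound gives (7). It also holds for sums over a Poisson process.

Let $k(j)=l$. Follow witnesses from $j$ until the level stops increasing. This gives particles $j=j_0,\dots,j_{\nu+1}$ and integers $l=l_0<\dots<l_\nu=l_{\nu+1}$ with
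$$w_{j_sj_{s+1}}\le u_{l_s-1},\qquad d_{j_sj_{s+1}}\le a_{l_{s+1}}\qquad(0\le s\le \nu).\tag9$$
These particles are distinct. Indeed, $j_0,\dots,j_\nu$ have the distinct levels $l_0,\dots,l_\nu$, and $j_{\nu+1}=j_s$ with $s<\nu$ would contradict (4) for $j_s$. The whole chain starts within $mu_{l-1}$ of $z_j(0)$.

With overwhelming probability we can embed $\{z_j(0)\}_{j\neq i}$ in a Poisson process of intensity $2Nf_0$. Call a point of this process *marked* if it begins a chain (9) of distinct points with $l_0=l$. By (3),
$$\prod_{s=0}^{\nu}Na_{l_{s+1}}^2u_{l_s-1}^4\le\frac{a_{l_\nu}^2}{a_l^2}\prod_{s=0}^\nu p_{l_s}\le p_l .$$
So (5) and Mecke's formula show that the marked points have intensity at most $CNp_lf_0$.

Partition $\mathbb R^6$ into cubes of diameter $u_{l-1}$. By (3), the sum of $Y$ over all points in one cube has mean at most $2Np_l\bar Y$. Put $B=4Np_l\bar Y+(L+1)\sup Y$. By M和ecke's formula and the Chernoff bound, the expected number of points whose cube has sum greater than $B$ is at most $2Ne^{-L}$. We may thus assume that every cube has sum at most $B$.

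Let $Y_Q$ be the sum over the marked points in a cube $Q$, truncated at $B$. It depends only on the points within $mu_{l-1}$ of $Q$. Hence the $Y_Q$ split into $O(1)$ families of independent variables. The Chernoff bound gives
$$\sum_QY_Q\le C(Np_l\bar Y+LB).$$
Finally, particles whose chain passes through $i$ lie in $O(1)$ cubes and contribute at most $CB$. Since $Np_l=a_l^{-2}$, this proves (8). ∎

### 3.3 Motion inside a cluster

**Lemma 6.** *Suppose that $n$ particles satisfy, on $[t_0,t_1]\subset[0,T]$,*
$$\dot x_i=v_i,\qquad\dot v_i=E(t,x_i)+\frac1N\sum_{j\le n,\ j\ne i}K_r(x_i-x_j)+\dot J_i ,$$
*where each $J_i$ has oscillation at most $\delta$. If $n\ge2$, assume $\delta\ge\sqrt\kappa$. Then*
$$|z_i(t)-\phi_{t,t_0}(z_i(t_0))|\le C_n\delta .$$

*Proof.* We use induction on $n$, with $C_n$ increasing. The case $n=1$ is Gronwall's inequality.

Let $B$ be a large constant, and let $t'$ be the first time at which the diameter of $\{z_i\}$ is at least $nB\delta$. Since $K_r$ is odd, before $t'$ the barycentre solves the one-particle equation with an impulse of size $C(1+nB)\delta$. This proves the claim up to $t'$, or up to $t_1$ if there is no such time.

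At time $t'$ the particles split into two nonempty groups at phase-space distance at least $B\delta$. Restart all characteristics at $t'$. As long as all deviations are at most $c_0B\delta/4$, Lemma 3 bounds the impulse between two particles of different groups by $C\kappa/(B\delta)\le C\delta/B$.

For large $B$, each group therefore satisfies the hypothesis with $2\delta$. Its deviations are at most $2C_{n-1}\delta<c_0B\delta/4$. By continuity this holds up to $t_1$. The Lipschitz bound for $\phi$ joins the two time intervals. ∎

### 3.4 The bootstrap

Put $\lambda=(\log N)^{2/3}$ and $e(t)=e^{\lambda(t-T)}$, so that $N^{-o(1)}\le e(t)\le1$. Let $t_*\le T$ be maximal such that
$$|v_i-\bar v_i|\le a_{k(i)}e(t)\qquad\text{for all }i\text{ and all }t\le t_*.$$
On $[0,t_*]$ we then have $|x_i-\bar x_i|\le\delta_{k(i)}(t)$, where $\delta_k(t)=a_ke(t)/\lambda$.

Fix $i$ and write $k=k(i)$, $\omega_*=C_1a_k/\Lambda$, $x_{ij}=x_i-x_j$ and $\bar x_{ij}=\bar x_i-\bar x_j$. All probabilistic estimates below are imposed for every possible value of $k$. A term is *negligible* if it is at most $a_kN^{-\eta}$ for a fixed $\eta>0$. We claim that, for $t\le t_*$,
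$$J_i(t):=\int_0^t\Big(\frac1N\sum_{j\text{ external}}K_r(x_{ij})-E(s,x_i)\Big)ds$$
satisfies
$$|J_i(t)|\le C\frac{\log N}{\lambda^2}\,a_ke(t)+\text{negligible}.\tag{10}$$

Assume (10). Apply Lemma 6 to each cluster, recalling that $\sqrt\kappa=a_m\Lambda^{-1/2}$. It gives $|v_i-\bar v_i|\le o(1)\,a_{k(i)}e(t)$, so $t_*=T$. Hence
$$|z_i-\bar z_i|\le2a_m=2\Lambda^{1/2}N^{-(1-c)/2},$$
which proves Theorem 1. It remains to prove (10).

**Step 1: the sum along characteristics.** Split the double time integral defining $\omega_{ij}^2$ according to which of the two distances is smaller. Lemma 3 gives
$$(N\omega_{ij})^2\le\frac C{w_{ij}}\int_0^T(|\bar x_{ij}|+r)^{-3}dt .$$
We have $Cw_{ij}\ge|\bar z_i-\bar z_j|$ and $\int f_t(x,v)|v-v'|^{-1}dv\le C$. Therefore
$$\mathbb E[\omega_{ij}^2\mid z_i(0)]\le CN^{-2}\log N.$$

Apply Bernstein's inequality, on a time grid of spacing $N^{-2}$, to
$$\frac1N\sum_{j\neq i}\mathbf 1_{\omega_{ij}\le\omega_*}\int_0^tK_r(\bar x_{ij})\,ds .$$
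With overwhelming probability this sum stays within $CL(N^{-1/2}+\omega_*)$ of its conditional mean. The truncation changes that mean by at most $C\log N/(N\omega_*)$. By Lemma 4, the sum contains every external $j$ and at most $n$ other terms.

Finally, oddness gives $|K_r*\rho-E|\le Cr^{1+\vartheta}$, where $\vartheta$ is the Hölder exponent of $\rho$. All these errors are negligible. So $J_i$ is negligible when every $x_j$ is replaced by $\bar x_j$.

**Step 2: the Lipschitz part.** Replacing $E(s,\bar x_i)$ by $E(s,x_i)$ costs at most $C\int_0^t\delta_k$, which is allowed in (10).

For an external $j$, put $l=k(j)$ and $\delta=\delta_{\max(k,l)}(s)$. Call the time $s$ *near* for $j$ if $|\bar x_{ij}|+r\le4\delta$. Then
$$|K_r(x_{ij})-K_r(\bar x_{ij})|\le CG_\delta(\bar x_{ij})+\frac{C\,\mathbf 1_{\rm near}}{(|x_{ij}|+r)^2},\tag{11}$$
where $G_\delta(y)=(|y|+r)^{-2}\min\big(1,\delta/(|y|+r)\big)$.

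As a function of $z_j(0)$, with $k$ and $l$ fixed,
$$Y=\frac{\mathbf 1_{\omega_{ij}\le\omega_*}}N\int_0^tG_\delta(\bar x_{ij})\,ds$$
is at most $\omega_*$. By (2) it has size $Ca_{\max(k,l)}e(t)\log N/(N\lambda^2)$. By monotonicity, it suffices to take $t$ on a grid of spacing at most $1/\lambda$.

By (7), the particles with $l\le k$ contribute at most the right side of (10). By (8), those of a level $l>k$ contribute at most $CL^2\big(\log N/(Na_l)+\omega_*\big)$, which is negligible.

**Step 3: near times.** If $j$ has a near time, Lemma 4(a) gives
$$w_{ij}>u_*:=u_{\min(k,m-1)}\ge\max(u_k,\Lambda a_m).$$
So Lemma 3 applies to the true relative position $x_{ij}$. Let $s_j$ minimise $|x_{ij}|$ among the near times in $[0,t]$, and let $b_j\le6\delta(s_j)$ be the minimum. The last term in (11) contributes at most
$$\frac C{Nw_{ij}(b_j+r)}.\tag{12}$$

Split these particles into classes $u<w_{ij}\le2u$, where $u=2^\nu u_*\le1$. In the last class, drop the upper bound on $w_{ij}$.

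Fix a class and put $\varrho=\min(r/u,a_k)\ge r$. Divide $[0,T]$ into equal intervals of length $\theta$ between $\varrho/(2\lambda a_k)$ and $\varrho/(\lambda a_k)$. There are at most $C\lambda(1+a_ku/r)$ of them, and (3) gives $a_m/u\le\theta$.

For each interval $I$ meeting $[0,t]$, the velocity bound gives a point $h_I\in r\mathbb Z^3$ with $|h_I|\le1$ and $|x_i-\bar x_i-h_I|\le2\varrho$ on $I\cap[0,t]$. If $s_j\in I$, then at time $s_j$,
$$|\bar x_j-\bar x_i-h_I|\le4\max(b_j,\varrho,a_l).$$

Let $\Sigma(b)$ be the sum of $1/w_{ij}$ over those $j$ in the class for which $\bar x_j$ comes within $4b$ of $\bar x_i+h_I$ during $I$. We need only the values $b=a_l$ and $b=2^\nu\varrho\le a_m$. There are polynomially many choices of $(i,k,u,I,h_I,b)$. Hence (6) and Lemma 5 give, for all of them at once,
$$\Sigma(b)\le CNb^2u^3\theta+L/u ,$$
and they bound the part of $\Sigma(a_l)$ coming from level $l\ge1$ by $CL^2/u$.

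We now sum (12) over the particles with $s_j\in I$.

- Those with $a_l>\max(b_j,\varrho)$ have $l\ge1$. They contribute at most $C\kappa L^2/u$.
- Those with $\varrho\ge\max(b_j,a_l)$ contribute at most $C\kappa\Sigma(\varrho)\le C(ru\theta+\kappa L/u)$. This case is empty if $k=0$, because then $l=0$ and $4\delta_0<r$.
- The others have $b_j\ge\max(\varrho,a_l)$. Since $6\delta_l<a_l$, this forces $b_j\le6\delta_k(s_j)$. Summing $C\Sigma(b)/(Nb)$ over dyadic $b$ bounds their contribution by $C(u^3\theta\sup_I\delta_k+\kappa L/u)$.

Finally, sum over $I$ and $u$. The terms containing $\kappa/u$ total at most $C\lambda L^3(\kappa/u_k+a_k/M)$, which is negligible. The terms $ru\theta$ total at most $Cr$, which is negligible since they occur only for $k\ge1$. The remaining terms total at most $Ca_ke(t)/\lambda^2$. This proves (10). ∎

## 4. Proof of Theorem 2

Increasing $\alpha$ if necessary, we assume $3/2<\alpha<9-\sqrt{51}$. The exponent $\beta>0$ may decrease from line to line.

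Since $\nabla K$ is locally integrable, $\nabla E$ is bounded and continuous. Also, $\langle\phi_{t,s}z\rangle$ is comparable to $\langle z\rangle$. Hence $f_t$ and $\nabla f_t$ decay exponentially. It follows that $\nabla^2E=\nabla K*\nabla\rho$ is bounded and continuous, so the flow has bounded second derivatives. Thus
$$f_t\le Ce^{-|z|/C},\qquad|\nabla\log f_t|+|\nabla^2\log f_t|\le C\langle z\rangle^q.\tag{13}$$

### 4.1 Stopping and domination

Write $Z_t=(z_i(t))_i$ and set
$$F_i=\frac1N\sum_{j\ne i}K(x_i-x_j)-E(t,x_i),\qquad S_t=\sum_i\log\frac{f_0(z_i(0))}{f_t(z_i(t))}.$$
The Vlasov equation gives $\dot S_t=-\sum_iF_i\cdot\nabla_v\log f_t(z_i)$.

Attach to each particle an independent uniform mark $\epsilon_i\in\{\pm1\}^3$. The marks are constant in time and do not affect the motion. We include them in $z_i$ without changing notation. We will estimate
$$V=\sum_iF_i\cdot\psi(t,z_i)$$
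for the two choices $\psi=\nabla_v\log f_t$ and $\psi=\epsilon$. The first controls $S_t$ and the second controls the trajectories. In both cases $\psi$ has conditional mean zero given $x$, and $|\psi|+|\nabla\psi|\le C\langle z\rangle^q$.

From now on, $\mathbb P_t$, $\mathbb E_t$ and $\|\cdot\|_p$ refer to *independent* marked particles with law $f_t$. All estimates are uniform in $t\in[0,T]$.

Let $\tau(A)$ be the first time at which $|S_t|=A$ or two positions are within distance $N^{-2}$, capped at $T$. On $\{t<\tau(A)\}$ the particle flow exists, is injective and preserves volume. Moreover, $f_0^{\otimes N}(Z_0)\le e^Af_t^{\otimes N}(Z_t)$ there. Thus, for $Y\ge0$,
$$\mathbb E\big[\mathbf 1_{t<\tau(A)}Y(Z_t)\big]\le e^A\|Y\|_1.\tag{14}$$

### 4.2 Two inequalities for independent variables

A kernel is *degenerate* if its mean in each variable vanishes. For a kernel $h(z,z')$, write
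$$U[h]=\frac1N\sum_{i\ne j}h(z_i,z_j),\qquad \pi h=(1-\mathbb E_z)(1-\mathbb E_{z'})h,$$
where $\mathbb E_z$ averages over $z$ with law $f_t$.

The von Bahr–Esseen inequality [1] states that $\|\sum d_i\|_p^p\le2\sum\|d_i\|_p^p$ for martingale differences and $1\le p\le2$. Order the indices and apply it successively to the largest one. For a degenerate kernel of $k$ variables, this gives
$$\Big\|\sum_{i_1,\dots,i_k\text{ distinct}}h(z_{i_1},\dots,z_{i_k})\Big\|_p\le C_kN^{k/p}\|h\|_p,\qquad1\le p\le2.\tag{15}$$

Put $\|h\|_{2,\infty}=\sup_z\|h(z,\cdot)\|_2+\sup_z\|h(\cdot,z)\|_2$. For a bounded degenerate kernel of two variables, the Giné–Latała–Zinn inequality [5, Section 3] gives
$$\mathbb P_t(|U[h]|>y)\le C\exp\left(-\frac1C\min\Big\{\frac y{\|h\|_2},\Big(\frac{y\sqrt N}{\|h\|_{2,\infty}}\Big)^{2/3},\Big(\frac{yN}{\|h\|_\infty}\Big)^{1/2}\Big\}\right).\tag{16}$$
Here we have bounded the operator norm in their statement by $\|h\|_2$.

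### 4.3 Decomposition into scales

Choose $\sigma>0$ small and $p\in(3/2,3/\alpha)$ close to $3/\alpha$. Put
$$\ell_*=N^{-(1+\sigma)/(3-\alpha)}\ge N^{-1},\qquad\theta_\ell=\ell^{4-2\alpha-2\sigma}.$$
Then $\ell\le\theta_\ell\le1$ for $\ell\le1$. We can make the choice so that
$$N^{3/p-2}\,\theta_\ell^{1+1/p}\,\ell^{2/p-\alpha}\le N^{-\beta}\qquad(\ell_*\le\ell\le1).\tag{17}$$
To see this, note that it suffices to check the two endpoints. At $\sigma=0$ and $p=3/\alpha$, the exponents of $N$ there are
$$\alpha-2\qquad\text{and}\qquad-\frac{\alpha^2-18\alpha+30}{3(3-\alpha)}.$$
Both are negative for $\alpha<9-\sqrt{51}$. This is the only place where we need more than $\alpha<2$.

Let $\varphi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Let $\ell_0$ be a small constant, to be fixed below. For $\ell=2^{-j}\ell_0\ge\ell_*$ with $j\ge0$, define
$$K_\ell=\big(\varphi(|x|/\ell)-\varphi(2|x|/\ell)\big)K,\qquad K_\infty=\big(1-\varphi(|x|/\ell_0)\big)K.$$
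We also cut off distant particles and very slow pairs. With $\nu_\ell=N^{\sigma-1}\ell^{1-\alpha}$, put
$$k_\ell=K_\ell(x-x')\cdot\psi(t,z)\,\varphi(|z|/L)\big(1-\varphi(|z-z'|/\nu_\ell)\big),$$
$$k_\infty=K_\infty(x-x')\cdot\psi(t,z)\,\varphi(|z|/L).$$

Since $\psi$ has conditional mean zero,
$$V=U\big[\pi\big(K(x-x')\cdot\psi(z)\big)\big]-\frac1N\sum_iE(x_i)\cdot\psi(z_i).$$
The last sum is centred, with $L^1$ norm $O(N^{-1/2})$. For the parts that were cut off, use $\|U[\pi h]\|_1\le4N\|h\|_1$. We obtain
$$V=U[\pi k_\infty]+\sum_\ell U[\pi k_\ell]+R_*,\tag{18}$$
$$\|R_*\|_1\le CN^{-1/2}+CN\Big(\ell_*^{3-\alpha}+e^{-L/C}+\sum_\ell\ell^{3-\alpha}\nu_\ell^3\Big)\le CN^{-\beta}.$$
The last step uses $N\ell^{3-\alpha}\nu_\ell^3\le N^{3\sigma+4\alpha-8}$ and the smallness of $\sigma$.

### 4.4 The corrector

Fix $\ell$ and write $\theta=\theta_\ell$. Let
$$k_\ell^s=k_\ell(t+s,\phi_{t+s,t}z,\phi_{t+s,t}z'),$$
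taken to be zero if $t+s>T$. Define
$$w_\ell=\int_0^\theta\Big(1-\frac s\theta\Big)k_\ell^s\,ds,\qquad\bar k_\ell=\frac1\theta\int_0^\theta k_\ell^s\,ds,\qquad W_\ell=U[\pi w_\ell].$$
The derivative of $w_\ell$ along a pair of characteristics is $\bar k_\ell-k_\ell$. The same identity holds after applying $\pi$, because the flow carries $f_t$ to $f_{t+s}$.

Let $\dot W_\ell$ denote the derivative along (1), viewed as a function of time and configuration.

**Lemma 7.** *There are a degenerate kernel $h_\ell$ and functions $D_\ell,R_\ell$ such that*
$$U[\pi k_\ell]=-\dot W_\ell+U[h_\ell]+D_\ell+R_\ell .\tag{19}$$
*For small $\ell_0$, the following bounds hold with constants independent of $\ell_0$:*

*(a) $\|w_\ell\|_2+\|h_\ell\|_2+\|D_\ell\|_1\le C\ell^\sigma$.*

*(b) $\|w_\ell\|_\infty\le CL^qN^{1-\sigma}$, $\ \|w_\ell\|_{2,\infty}\le CL^q$, and $\|h_\ell\|_\infty\le CL^q\ell^{-2}$.*

*(c) $\|D_\ell-\mathbb E_tD_\ell\|_{3/2}\le CN^{-1/3}\ell^{-3}$ and $\|R_\ell\|_{3/2}\le CN^{-\beta}$.*

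*Proof.* **Bounds on the corrector.** Let $\chi_s$ indicate that the two characteristics have positions within distance $\ell$ at time $t+s\le T$. Put $\chi=\int_0^\theta\chi_s\,ds$ and $\mu=\langle z\rangle^q+\langle z'\rangle^q$.

Lemma 3 gives $\chi\le C\ell/|z-z'|$. Changing variables to time $t+s$ and using (13) gives, uniformly in $z$,
$$\int\langle z'\rangle^n\big(1+|z-z'|^{-a}\big)\chi_sf_t(z')\,dz'\le C_{n,a}\ell^3\qquad(n\ge0,\ 0\le a<3).\tag{20}$$

We have $|w_\ell|+\theta|\bar k_\ell|\le C\mu\ell^{-\alpha}\chi$. Using $\chi^2\le C\ell\chi/|z-z'|$ and (20),
$$\|w_\ell\|_2+\|\bar k_\ell\|_2\le C\ell^{2-\alpha}\theta^{-1/2}=C\ell^\sigma.$$
On the support of $k_\ell$ we have $|\psi|\le CL^q$. On the support of $w_\ell$ we have $|z-z'|\ge\nu_\ell/C$. These facts give the bounds on $w_\ell$ in (b), and also
$$\|w_\ell\|_\infty+\|\bar k_\ell\|_\infty\le CL^q\ell^{-\alpha}.$$

Let $g_0=\nabla_v[w_\ell(z,z')+w_\ell(z',z)]$. The position at time $t+s$ has $v$-derivative $O(s)$, so
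$$|g_0|\le C\mu\ell^{-\alpha-1}\int_0^\theta\Big(s+\ell+\frac\ell{|z-z'|}\Big)\chi_s\,ds.\tag{21}$$
Use $\chi^p\le C(\ell/|z-z'|)^{p-1}\chi$ and (20) with $a=2p-1<3$. This yields
$$\|g_0\|_p\le C\theta^{1+1/p}\ell^{2/p-\alpha}.\tag{22}$$

**Differentiation.** Set
$$\tilde w=\pi w_\ell(z,z')+\pi w_\ell(z',z),\qquad g=\nabla_v\tilde w=(1-\mathbb E_{z'})g_0,$$
and $H(z,z')=K(x-x')-E(t,x)$. The chain rule gives
$$\dot W_\ell=U[\pi\bar k_\ell]-U[\pi k_\ell]+\frac1N\sum_{i\ne j}F_i\cdot g(z_i,z_j).$$
The last sum equals
$$D_\ell+\frac1{N^2}\sum_{i,j,k\text{ distinct}}H(z_i,z_k)\cdot g(z_i,z_j),$$
where
$$D_\ell=\frac1{N^2}\sum_{i\ne j}d(z_i,z_j),\qquad d=\big(K(x-x')-2E(t,x)\big)\cdot g.$$

**The three-body term.** The kernel $H(z,z'')\cdot g(z,z')$ has mean zero in $z'$ and in $z''$. By integration by parts in $v$, its mean in $z$ is
$$\Gamma(z',z'')=-\mathbb E_z\big[H(z,z'')\cdot\nabla_v\log f_t(z)\;\tilde w(z,z')\big].$$
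Both $\mathbb E_z[|H(z,z'')|\langle z\rangle^{2q}]$ and $\mathbb E_{z''}|H(z,z'')|$ are uniformly bounded. Hence $\|\Gamma\|_\infty\le C\|\tilde w\|_\infty$, and Cauchy–Schwarz with weight $|H|$ gives $\|\Gamma\|_2\le C\|\tilde w\|_2$.

Put $h_\ell=\pi\bar k_\ell+\frac{N-2}N\Gamma$. It is degenerate and satisfies (a) and (b). What remains of the three-body term is $R_\ell$, which is $N^{-2}$ times the sum of the degenerate kernel $H\cdot g-\Gamma$. Since $p\alpha<3$, the mean $\mathbb E_{z''}|H|^p$ is bounded. By (15), (22) and (17),
$$\|R_\ell\|_p\le CN^{3/p-2}\|g\|_p\le CN^{-\beta}.$$

**The two-body term.** We have $\|d\|_1\le C\|(1+|x-x'|^{-\alpha})g_0\|_1$. Put $b=s+\ell$. We claim that
$$\Big\|\mu\,(1+|x-x'|^{-\alpha})\Big(b+\frac\ell{|z-z'|}\Big)\chi_s\Big\|_1\le C\ell^3b^{1-\alpha}.\tag{23}$$
On $|x-x'|\ge b$ this follows from (20).

On $|x-x'|<b$, fix $z$ and $x'$. If $\ell_0$ is small, then so is $s$. Changing $v'$ by $\Delta v'$ then moves the position at time $t+s$ by at least $s|\Delta v'|/2$. So the set of $v'$ with $\chi_s=1$ has diameter at most $4\ell/s$. The $v'$-integral therefore contributes at most
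$$C\langle z\rangle^q\big(b(\ell/b)^3+\ell(\ell/b)^2\big)\le C\langle z\rangle^q\ell^3b^{-2}.$$
For $s\le\ell$ this bound follows from (13) alone. The $x'$-integral contributes $Cb^{3-\alpha}$, which proves (23).

By (21) and (23), and since $\alpha<2$,
$$\|D_\ell\|_1\le C\ell^{2-\alpha}\int_0^\theta(s+\ell)^{1-\alpha}ds\le C\ell^\sigma.$$
Finally, $|g_0|\le C\mu\ell^{-3}(1+|v-v'|^{-1})$, so $\|d\|_{3/2}\le C\ell^{-3}$. Split $d-\mathbb E_td$ into two centred functions of one variable and $\pi d$. Applying (15) to each part gives the first bound in (c). ∎

### 4.5 Estimates along the stopped dynamics

**Proposition 8.** *There is $T_0>0$ with the following property. For each choice of $\psi$ and each $1\le A\le\log N$, there is a random variable $\mathcal E_A\ge0$ such that*
$$\mathbb E\,\mathcal E_A\le Ce^A(e^{-2A}+N^{-\beta})$$
*and*
$$\Big|\int_s^tV\Big|\le \frac A4+\mathcal E_A\qquad\text{whenever }0\le s\le t\le\min(\tau(A),s+T_0).$$

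*Proof.* We first bound the correctors uniformly in time. Put $y_\ell=A\ell^{\sigma/2}\ge N^{-\sigma/2}$. By (16) and Lemma 7,
$$\mathbb P_t(|W_\ell|>y_\ell)\le C\exp(-A\ell^{-\sigma/2}/C)+C\exp(-N^\beta).$$
Fix $\ell_0$ so small that $\sum_\ell\ell^{\sigma/2}\le1/16$ and the first exponential is at most $e^{-6A}\ell^{12}$. The second obeys the same bound for large $N$.

Equation (19) and Lemma 7 give $\|W_\ell\|_{3/2}+\|\dot W_\ell\|_{3/2}\le C\ell^{-3}$. By Hölder's inequality,
$$\big\|(|W_\ell|+|\dot W_\ell|)\mathbf 1_{|W_\ell|>y_\ell}\big\|_1\le Ce^{-2A}\ell .$$
Differentiate $(|W_\ell|-y_\ell)_+$ along the trajectory and use (14). This gives
$$\mathbb E\sup_{t\le\tau(A)}(|W_\ell|-y_\ell)_+\le Ce^{-A}\ell.\tag{24}$$

Now put $\ell_1=N^{-1/10}$ and
$$h=\pi k_\infty+\sum_{\ell\ge\ell_1}h_\ell,\qquad c_t=\sum_{\ell\ge\ell_1}\mathbb E_tD_\ell .$$
By (18) and Lemma 7,
$$V=-\sum_\ell\dot W_\ell+U[h]+c_t+R,$$
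$$\|h\|_2+|c_t|\le C,\qquad\|h\|_\infty\le N^{1/4},\qquad\|R\|_1\le CN^{-\beta}.$$
Here $R$ contains $R_*$, all the $R_\ell$, the centred $D_\ell$ for $\ell\ge\ell_1$, and $U[h_\ell]+D_\ell$ for $\ell<\ell_1$.

By (16) and Cauchy–Schwarz, there is a constant $B\ge\sup_t|c_t|$ such that
$$\big\|U[h]\mathbf 1_{|U[h]|>BA}\big\|_1\le Ce^{-2A}.$$
Take $T_0=1/(16B)$ and
$$\mathcal E_A=2\sum_\ell\sup_{t\le\tau(A)}(|W_\ell|-y_\ell)_++\int_0^{\tau(A)}\big(|R|+|U[h]|\mathbf 1_{|U[h]|>BA}\big)\,dt .$$
The remaining contributions to $\int_s^tV$ total at most $2\sum_\ell y_\ell+2BAT_0\le A/4$. The bound on $\mathbb E\,\mathcal E_A$ follows from (14) and (24). ∎

### 4.6 Conclusion

Let $n=\lceil T/T_0\rceil$ and $A_j=2^jA$. Take $1\le A\le\beta'\log N$, with $\beta'>0$ so small that $A_n\le\log N$ and $e^{A_n}N^{-\beta/2}\le e^{-A}$. Write $\tau=\tau(A_n)$.

**The dynamics is not stopped.** Outside an event of probability $Ce^{-A}$, Markov's inequality gives $\mathcal E_{A_j}<A_j/4$ for all $1\le j\le n$ and both choices of $\psi$.

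Take $\psi=\nabla_v\log f$, so that $V=-\dot S$. Up to $\tau(A_j)$, the increment of $S$ over a time at most $T_0$ is less than $A_j/2$. By induction, $|S|<A_j$ up to time $\min(jT_0,T)$, as long as no pair comes within distance $N^{-2}$. So $\tau$ is not triggered by $S$.

Initially, some pair is within distance $2N^{-2}$ with probability at most $CN^{-4}$. If a pair moves from distance $2N^{-2}$ to $N^{-2}$ by time $\tau$, then
$$N^2\int_0^\tau\sum_{i\ne j}|v_i-v_j|\,\mathbf 1_{|x_i-x_j|\le2N^{-2}}\,dt\ge1.$$
By (14), the left side has expectation at most $Ce^{A_n}N^{-2}$.

Let $\mathcal G$ be the event that, on all of $[0,T]$, no pair comes within distance $N^{-2}$ and $|S|<A_n$. We have shown that $\mathbb P(\mathcal G)\ge1-Ce^{-A}$.

**Mean-square deviation.** Let $I(t)=\big(\int_0^tF_i\big)_i\in\mathbb R^{3N}$. Since $E$ is Lipschitz, Gronwall's inequality gives
$$\sup_{t\le\tau}\|(z_i-\bar z_i)_i\|\le C\sup_{t\le\tau}\|I(t)\|\tag{25}$$
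in both the Euclidean norm and the maximum norm.

With $\psi=\epsilon$, the bound on $\mathcal E_{A_n}$ gives $\sup_{t\le\tau}|\sum_i\epsilon_i\cdot I_i(t)|\le CA$ outside an event of probability $Ce^{-A}$.

The trajectories and $\tau$ are independent of the marks. Condition on the trajectories and choose a time $t\le\tau$ maximising the Euclidean norm $|I(t)|$. By the Paley–Zygmund inequality, $|\sum_i\epsilon_i\cdot I_i(t)|\ge|I(t)|/2$ with conditional probability at least $3/16$. Hence $\sup_{t\le\tau}|I(t)|\le CA$ outside an event of probability $Ce^{-A}$. With (25), this is the mean-square bound.

**Maximal deviation.** Put $K^<=K-K_\infty-\sum_{\ell\ge\ell_1}K_\ell$ and
$$F_i^<=\frac1N\sum_{j\ne i}\big(K^<(x_i-x_j)-K^<*\rho(x_i)\big).$$
The argument for (18), together with Lemma 7, gives
$$\sum_i\epsilon_i\cdot F_i^<=-\sum_{\ell<\ell_1}\dot W_\ell+R',\qquad\|R'\|_1\le CN^{-\beta}.$$
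Apply Khintchine's inequality conditionally on the trajectories, and then (14) and (24). This gives
$$\mathbb E\sup_{t\le\tau}\max_i\Big|\int_0^tF_i^<\Big|\le C\,\mathbb E\sup_{t\le\tau}\Big|\int_0^t\sum_i\epsilon_i\cdot F_i^<\Big|\le Ce^{A_n}N^{-\beta}.$$

The kernel $K-K^<$ is bounded by $CN^{1/5}$. Hoeffding's inequality therefore gives $\|\max_i|F_i-F_i^<|\|_1\le CN^{-1/4}$. By (14), (25) and Markov's inequality,
$$\max_i\sup_{t\le\tau}|z_i-\bar z_i|\le CN^{-\beta/2}$$
outside an event of probability $Ce^{-A}$.

**Marginals.** Take $A=\beta'\log N$. Conditional on $\mathcal G$, the law of $Z_t$ is symmetric, and its density is at most $2e^{A_n}f_t^{\otimes N}$. Its relative entropy with respect to $f_t^{\otimes N}$ is therefore at most $C\log N$.

Relative entropy with respect to a product measure is superadditive, so the $k$-particle marginal has relative entropy at most $Ck\log N/N$. Pinsker's inequality and $\mathbb P(\mathcal G^c)\le CN^{-\beta'}$ give the total variation bound. Replacing $\beta$ by $\min(\beta/2,\beta')$ completes the proof. ∎
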